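\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Frac}{Frac}

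\title[Inversion and composition]{On the inversion and composition of functions defined by linear differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ritt proved in 1925 that an elementary function with an elementary inverse is a composition of algebraic functions, exponentials and logarithms. We reach the same conclusion assuming only that the function and its inverse can be obtained by solving a succession of algebraic equations and linear differential equations of arbitrary order. In particular, a Liouvillian function with a Liouvillian inverse is elementary. We also determine the pairs of transcendental holonomic functions whose composition is holonomic, and the holonomic functions whose inverse is holonomic.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $f$ be a holomorphic function of one variable $z$. We call $f$ an \emph{$\cL$-function} if the differential field generated over $\CC$ by $z$ and $f$ embeds, over $\CC(z)$, in a field built from $\CC(z)$ by finitely many extensions, each of them algebraic or Picard--Vessiot. Examples are the elementary functions, the Liouvillian functions, the holonomic functions (solutions of nonzero linear differential equations over $\CC(z)$) and the $D^n$-finite functions of \cite{JPS}. The class is stable under field operations, integration and composition. All our statements are local: discs are shrunk and branches are chosen whenever necessary.

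Inversion does not preserve this class, and composition does not preserve holonomy. This raises the following problem.

\begin{question}
Which $\cL$-functions have a compositional inverse that is again an $\cL$-function? When is the composition of two holonomic functions holonomic?
\end{question}

For elementary functions, the first part was settled a century ago.

\begin{thm}[Ritt \cite{Ritt}]\label{thm:ritt}
If $f$ and its inverse are elementary, then $f$ is a composition of finitely many algebraic functions, exponentials and logarithms.
\end{thm}

An algebraic proof is due to Risch \cite{Risch}. Outside the elementary class, Rosenlicht \cite{Ros69} showed that certain equations involving a function and its logarithm have no Liouvillian solution, which applies to Lambert's function \cite{BCDJ}. Monodromy provides further obstructions \cite{Kh}. These results exclude particular inverses. To our knowledge, the classification has remained open even for Liouvillian functions. We obtain it for all $\cL$-functions.

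\begin{thm}[Consequence of Theorem \ref{thm:main} in Section \ref{sec:inversion}]\label{thm:A}
A nonconstant function $f$ and its inverse are both $\cL$-functions if and only if $f$ is a composition of finitely many algebraic functions, exponentials and logarithms.
\end{thm}

\begin{remark}
1. Theorem \ref{thm:A} contains Theorem \ref{thm:ritt}, which is not used in its proof.

2. The inverse of a nonelementary Liouvillian function is never Liouvillian. If an elementary function has no elementary inverse, then integrals and linear differential equations will not produce its inverse either.

3. Linearity matters, since the differentially algebraic functions are stable under inversion.
\end{remark}

For holonomic functions the composition can be taken very short.

\begin{cor}[Section \ref{sec:special}]\label{cor:A}
Let $f$ be transcendental, and algebraic over the field generated by finitely many holonomic functions. The inverse of $f$ is an $\cL$-function if and only if
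$$f=\beta_1\circ\varphi\circ\beta_2,$$
where $\beta_1,\beta_2$ are algebraic and $\varphi$ is $\exp$, $\log$ or a power $z\mapsto z^c$.
\end{cor}

For instance, the inverses of $\operatorname{erf}$, $\operatorname{Ei}$, $\operatorname{Ai}$, $J_0$, $ze^z$ and $z-\varepsilon\sin z$ (with $\varepsilon\ne0$) are not $\cL$-functions.

We turn to the second part of the Question. If $f$ is holonomic and $g$ is algebraic, then $f\circ g$ is holonomic \cite{Stanley}. When $f$ is algebraic, the problem is one of algebraic dependence between holonomic functions, which is the subject of \cite{HS,Singer,RS}. For transcendental $f$, Singer \cite{Singer} treated $f=\exp$: if $g$ and $e^g$ are holonomic, then $g'$ is algebraic. Steinmetz \cite{Steinmetz} proved that $f\circ g$ is never holonomic when $f$ is meromorphic on $\CC$, $g$ is entire, and both are transcendental. Multivalued functions behave differently, as $\sin(\sqrt2\arcsin z)$ shows.

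An \emph{exponential polynomial} is a finite sum $\sum_j q_j(u)e^{\lambda_ju}$ with $q_j\in\CC[u]$ and $\lambda_j\in\CC$. We say that it has \emph{rank one} if it is nonconstant and belongs to $\CC[u]$ or to $\CC[e^{\lambda u},e^{-\lambda u}]$ for some $\lambda$.

\begin{thm}[Section \ref{sec:comp}]\label{thm:B}
Let $f$ and $g$ be transcendental holonomic functions. Then $f\circ g$ is holonomic if and only if
$$g=p\circ u\quad\text{and}\quad f=q\circ p^{-1},$$
where $u$ is a function with algebraic derivative, $p$ and $q$ are exponential polynomials, and $p$ has rank one.
\end{thm}

Such an $f$ is elementary. So, for a nonelementary holonomic $f$, algebraic substitutions are the only holonomic substitutions that preserve holonomy.

\begin{cor}[Section \ref{sec:holinv}]\label{cor:B}
A transcendental function $f$ and its inverse are both holonomic if and only if $f=q\circ p^{-1}$, where $p$ and $q$ are exponential polynomials of rank one.
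\end{cor}

The method comes from Roques and Singer \cite{RS}. They convert an algebraic dependence between holonomic functions into a morphism between differential Galois groups, and then use this morphism to transport solutions from one equation to the other. Here the two groups are attached to different independent variables $y$ and $x$, so the first does not act on the solutions belonging to the second. Its Lie algebra does act, once each element has been corrected by a multiple of $d/dx$ so as to fix $x$. This correction is an infinitesimal version of the variation of constants of integration used by Liouville and Ritt. We also borrow the closed differential forms of Ax \cite{Ax} and Rosenlicht \cite{Ros76}. Our use of Chevalley's theorem on derived Lie algebras is close in spirit to the proof of the Ax--Schanuel theorem in \cite{BCFN}.

Section \ref{sec:not} fixes the notation, and Section \ref{sec:sep} contains two lemmas on separation of variables. In Section \ref{sec:change} we construct the corrected action. Section \ref{sec:simple} rules out simple Galois groups, and Section \ref{sec:first} treats $\Ga$ and $\Gm$. Theorem \ref{thm:A} is proved in Section \ref{sec:inversion} and the remaining statements in Section \ref{sec:app}.

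\section{Notations and conventions}\label{sec:not}

We work inside a differential field $U$ of characteristic zero, with derivation $u\mapsto u'$ and field of constants $C$. We assume that:
\begin{itemize}
\item $U$, and hence $C$, is algebraically closed;
\item every linear differential system over $U$ has a fundamental matrix with entries in $U$.
\end{itemize}
Any differential field with algebraically closed constants $C$ has such an extension. A bar denotes algebraic closure in $U$.

For $x\in U\setminus C$ we set $\partial_xu=u'/x'$. Since the independent variable will change, we call a subfield $E\supsetneq C$ \emph{differential} if it is stable under $\partial_x$ for one, and therefore every, $x\in E\setminus C$. The Picard--Vessiot extensions of $E$ and their Galois groups do not depend on the choice of $x$.

A \emph{tower over $x$} is a chain $\ol{C(x)}=B_0\subset\dots\subset B_n$ in which each $B_{i+1}$ is the algebraic closure of a Picard--Vessiot extension of $B_i$. We let $\cL(x)$ be the union of all the fields occurring in towers over $x$. It is an algebraically closed differential subfield, and $\cL(y)\subset\cL(x)$ for every nonconstant $y\in\cL(x)$.

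\begin{defin}
Two elements $x,y\in U\setminus C$ are \emph{linked} if there are nonconstant elements $x=u_0,u_1,\dots,u_n=y$ of $U$ such that, for each $i$, one of the following holds:
\begin{itemize}
\item $u_i$ and $u_{i+1}$ are algebraically dependent over $C$;
\item $u_{i+1}'=u_i'\,u_{i+1}$;
\item $u_i'=u_{i+1}'\,u_i$.
\end{itemize}
\end{defin}

This is an equivalence relation, and linked elements satisfy $\cL(x)=\cL(y)$.

We use the following standard facts \cite[Chapter 1]{vdPS}. Let $E$ be an algebraically closed differential subfield, $y\in E\setminus C$, and $\cE$ a Picard--Vessiot extension of $E$. Its Galois group $G$ is connected, and $\dim G$ is the transcendence degree of $\cE$ over $E$.
\begin{enumerate}
\item[(G1)] The Lie algebra $\fg$ of $G$ consists of the $E$-derivations of $\cE$ that commute with $\partial_y$. A $C$-basis of $\fg$ is an $\cE$-basis of the space of all $E$-derivations of $\cE$. The fixed field of a connected closed subgroup is the common kernel of its Lie algebra, and this Lie algebra is the annihilator of the fixed field in $\fg$.
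\item[(G2)] For every rational representation $\rho:G\to\GL_n(C)$ there is $W\in\GL_n(\cE)$ with $\sigma(W)=W\rho(\sigma)$ for $\sigma\in G$. Hence $\xi W=W\,d\rho(\xi)$ for $\xi\in\fg$.
\item[(G3)] If $G$ is commutative, then $\cE$ is generated by algebraically independent elements $a_1,\dots,a_r,\chi_1,\dots,\chi_s$ with $\partial_ya_i\in E$ and $\partial_y\chi_j/\chi_j\in E$. The maps $\xi\mapsto\xi a_i$ and $\xi\mapsto\xi\chi_j/\chi_j$ take constant values and form a basis of the dual of $\fg$.
\item[(G4)] If $M\supset E$ is a differential subfield, then the Galois group of $M\cE$ over $M$ is that of $\cE$ over $M\cap\cE$.
\end{enumerate}

By a \emph{logarithmic form} we mean an expression
\begin{equation}\label{eq:form}
\omega=dv+\sum_{j=1}^{\ell}\gamma_j\frac{du_j}{u_j}\qquad(\ell\ge0,\ u_j\neq0),
\end{equation}
where $\gamma_1,\dots,\gamma_\ell\in C$ are linearly independent over $\QQ$. For a derivation $\Delta$ we write $\omega(\Delta)=\Delta v+\sum\gamma_j\Delta u_j/u_j$. We need two further classical results.
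\begin{enumerate}
\item[(AR)] (Ax, Rosenlicht; \cite[Proposition 4]{Ros76}.) Let $C\subset k\subset k_1$ be fields, with $k$ algebraically closed, and let $v,u_j\in k_1$. If the form \eqref{eq:form} is zero in $\Omega_{k_1/k}$, then $v$ and all the $u_j$ lie in $k$.
\item[(Ch)] (Chevalley; \cite[Corollary 7.9]{Borel}.) Let $H$ be a connected linear algebraic group with Lie algebra $\fh$, and let $\fm\subset\fh$ be a Lie subalgebra. If $\fm$ lies in the Lie algebra of no proper closed subgroup of $H$, then $[\fm,\fm]=[\fh,\fh]$.
\end{enumerate}

\section{Separation of variables}\label{sec:sep}

In this section $E$ and $B$ are algebraically closed differential subfields, linearly disjoint over $C$. We fix $y\in E\setminus C$ and $x\in B\setminus C$, and we put $N=\ol{EB}$. The field $N$ carries two commuting derivations $D$ and $D^*$, defined by
$$D|_B=\partial_x,\quad D|_E=0,\qquad D^*|_E=\partial_y,\quad D^*|_B=0.$$

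\begin{lem}\label{lem:const}
\begin{enumerate}
\item The kernel of $D$ in $N$ is $E$.
\item Let $A$ be a square matrix over $B$. If $DZ=AZ$ has an invertible solution with entries in $N$, then it has one with entries in $B$.
\item Let $t\in N$. If $Dt\in B$, then $t\in B+E$. If $t\neq0$ and $Dt/t\in B$, then $t\in B^\times E^\times$.
\end{enumerate}
The same statements hold for $D^*$, with $E$ and $B$ exchanged.
\end{lem}

\begin{proof}
If $L$ is a differential field with constants $C$, and $E$ is given the zero derivation, then the field of constants of $\Frac(L\otimes_CE)$ is $E$. Moreover, a constant that is algebraic over a differential field is algebraic over the constants of that field. Taking $L=B$ gives (1).

Now let $L$ be a Picard--Vessiot extension of $B$ for $\partial_xZ=AZ$. By the same remark, $\Frac(L\otimes_CE)$ is a Picard--Vessiot extension of $(EB,D)$ for this system, and its transcendence degree is that of $L$ over $B$. An invertible solution over $N$ generates another Picard--Vessiot extension, which is algebraic. By uniqueness, $L$ is algebraic over $B$, so $L=B$. This proves (2).

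For (3), apply (2) to $A=\left(\begin{smallmatrix}0&Dt\\0&0\end{smallmatrix}\right)$ or to $A=(Dt/t)$, and then use (1).
\end{proof}

\begin{lem}\label{lem:sep}
Let $\omega$ be a logarithmic form \eqref{eq:form} with $v,u_j\in N$. If $\omega(D)\in B$, then $v\in B+E$ and $u_j\in B^\times E^\times$ for all $j$.
\end{lem}

\begin{proof}
Let $\delta$ be any $C$-derivation of $E$, extended to $N$ by zero on $B$. It commutes with $D$, so
$$D(\omega(\delta))=\delta(\omega(D))=0.$$
Hence $\omega(\delta)\in E$. As $\delta$ is arbitrary, the class of $\omega$ in $\Omega_{N/B}=N\otimes_E\Omega_{E/C}$ lies in $\Omega_{E/C}$.

Let $\Gamma$ be the group of field automorphisms of $N$ that fix $E$ pointwise and map $B$ onto itself. It acts on $\Omega_{N/B}$ and fixes the class of $\omega$. So, for $\sigma\in\Gamma$,
$$d(\sigma v-v)+\sum_j\gamma_j\frac{d(\sigma u_j/u_j)}{\sigma u_j/u_j}=0\quad\text{in }\Omega_{N/B}.$$
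By (AR), $\sigma v-v$ and the $\sigma u_j/u_j$ lie in $B$. Since $\sigma$ commutes with $D^*$, it follows that $D^*v$ and the $D^*u_j/u_j$ are fixed by $\Gamma$.

The fixed field of $\Gamma$ is $E$. Indeed, let $(b_i)$ be a transcendence basis of $B$ over $C$. The Galois group of $N$ over $E((b_i)_i)$ is contained in $\Gamma$, so a fixed element is a rational function of the $b_i$ over $E$. The translations $b_i\mapsto b_i+c_i$, with $c_i\in C$, extend to elements of $\Gamma$, so this rational function is constant.

Thus $D^*v\in E$ and $D^*u_j/u_j\in E$. We conclude by Lemma \ref{lem:const}(3) for $D^*$.
\end{proof}

\section{Changing the independent variable}\label{sec:change}

The following data are fixed in Sections \ref{sec:change} to \ref{sec:first}:
\begin{itemize}
\item an algebraically closed differential subfield $E$, and $y\in E\setminus C$;
\item a Picard--Vessiot extension $\cE$ of $E$, with Galois group $G$ and Lie algebra $\fg$, and the field $K=\ol{\cE}$;
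\item an element $x\in K\setminus E$, and the field $F=\ol{C(x)}\subset K$.
\end{itemize}
Each $\xi\in\fg$ extends uniquely to $K$, where it still commutes with $\partial_y$. We define
$$\xi^\flat=\xi-\xi(x)\,\partial_x .$$

\begin{lem}\label{lem:flat}
The derivation $\xi^\flat$ vanishes on $F$ and commutes with $\partial_x$. The map $\xi\mapsto\xi^\flat$ is a morphism of Lie algebras.
\end{lem}

\begin{proof}
Clearly $\xi^\flat x=0$. Since $K\partial_x=K\partial_y$ and $[\xi,\partial_y]=0$, we have $[\xi,K\partial_x]\subset K\partial_x$. Therefore $[\xi^\flat,\partial_x]$ and $[\xi^\flat,\eta^\flat]-[\xi,\eta]^\flat$ belong to $K\partial_x$. Both vanish at $x$, so both are zero.
\end{proof}

We next locate the first step at which a tower over $x$ interacts with $K$.

\begin{lem}\label{lem:step}
Assume that $K\cap\cL(x)\ne F$. There are an algebraically closed differential subfield $B\supset F$ and a Picard--Vessiot extension $\cB$ of $B$, with Galois group $H$, such that:
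\begin{enumerate}
\item $K$ and $B$ are linearly disjoint over $F$;
\item $H$ is $\Ga$ or $\Gm$, or its Lie algebra is simple;
\item $\ol{KB}\cap\cB\ne B$.
\end{enumerate}
\end{lem}

\begin{proof}
A connected linear algebraic group has a subnormal series of connected closed subgroups whose successive quotients are as in (2). By the Galois correspondence and (G4), every tower can therefore be refined to one whose steps all have such groups.

Choose a refined tower $F=B_0\subset\dots\subset B_n$ with $K\cap B_n\ne F$. Let $B=B_i$ be the last field of the tower that is algebraically independent from $K$ over $F$. Then $i<n$, and we write $B_{i+1}=\ol\cB$. Since $F$ is algebraically closed, (1) holds. The fields $\ol{KB}$ and $\cB$ are not algebraically independent over $B$. So the Galois group of $\ol{KB}\,\cB$ over $\ol{KB}$ has dimension less than $\dim H$, and (3) follows from (G4).
\end{proof}

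Until the end of Section \ref{sec:first} we assume that $K\cap\cL(x)\ne F$, and we fix $B$, $\cB$, $H$ as in Lemma \ref{lem:step}. We set
$$M=\ol{KB},\qquad N=\ol{EB}\subset M.$$
Note that $K\cap B=F$. Since $x$ is transcendental over $E$, the fields $E$ and $F$ are algebraically independent over $C$. Together with Lemma \ref{lem:step}(1), this shows that $E$ and $B$ are linearly disjoint over $C$. Thus Section \ref{sec:sep} applies to $N$.

By Lemma \ref{lem:step}(1), each $\xi^\flat$ extends uniquely to a derivation of $M$ vanishing on $B$. We keep the notation $\xi^\flat$ for it. The identities of Lemma \ref{lem:flat} hold on $K$ and on $B$, hence on $M$. We also put
$$\wt\xi=\xi^\flat+\xi(x)\,\partial_x .$$
This derivation of $M$ equals $\xi$ on $K$ and $\xi(x)\partial_x$ on $B$.

\begin{lem}\label{lem:descent}
Let $\omega$ be a logarithmic form \eqref{eq:form} with $v,u_j\in M$, and let $w\in M$. Suppose that
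$$\omega(\wt\xi)=\xi(x)\,w\quad\text{for all }\xi\in\fg.$$
Then $v$ and the $u_j$ lie in $N$, and $\omega(D)=w$.
\end{lem}

\begin{proof}
Let $\Delta$ be a derivation of $M$ that vanishes on $E$ and equals $\Delta(x)\partial_x$ on $B$. By (G1), $\Delta|_K=\sum m_i\xi_i$ with $m_i\in M$ and $\xi_i\in\fg$. The derivation $\Delta-\sum m_i\wt\xi_i$ vanishes on $K$ and on $B$, so it is zero. Hence $\omega(\Delta)=\Delta(x)w$.

This applies to all $N$-derivations of $M$, for which $\Delta(x)=0$. So $\omega$ is zero in $\Omega_{M/N}$, and (AR) gives $v,u_j\in N$. It also applies to any extension of $D$ to $M$, and this gives $\omega(D)=w$.
\end{proof}

\begin{lem}\label{lem:kernel}
The common kernel in $M$ of the derivations $\xi^\flat$, for $\xi\in\fg$, is $B$.
\end{lem}

\begin{proof}
If $v$ lies in this kernel, then $\wt\xi v=\xi(x)\partial_xv$ for all $\xi$. By Lemma \ref{lem:descent}, $v\in N$ and $Dv=\partial_xv$. On $N$ we have
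$$\partial_x=D+(\partial_xy)\,D^*,$$
because the two sides agree on $E$ and on $B$. Hence $D^*v=0$, and $v\in B$ by Lemma \ref{lem:const}.
\end{proof}

\section{The simple case}\label{sec:simple}

\begin{prop}\label{prop:simple}
The Lie algebra $\fh$ of $H$ is not simple.
\end{prop}

\begin{proof}
Suppose that it is. We first construct a surjective morphism $\fg\to\fh$, and then we use it to solve the equations of $\cB$ inside $N$.

Let $\cB_0=M\cap\cB$. This field is algebraically closed in $\cB$, so it is the fixed field of a connected closed subgroup $H_0$. Let $\fh_0$ be the Lie algebra of $H_0$. By Lemma \ref{lem:step}(3), $\fh_0\ne\fh$.

By (G1), we can choose $\eta_1,\dots,\eta_r\in\fh$ whose restrictions to $\cB_0$ form a basis of the $U$-space of $B$-derivations $\cB_0\to U$. For $\xi\in\fg$, write
$$\xi^\flat|_{\cB_0}=\sum_i m_i\,\eta_i|_{\cB_0},\qquad m_i\in U.$$
As $\xi^\flat$ and the $\eta_i$ commute with $\partial_x$, we get $\sum(\partial_xm_i)\eta_i|_{\cB_0}=0$. So the $m_i$ are constants, and $\xi^\flat$ agrees on $\cB_0$ with an element of $\fh$. In particular $\xi^\flat(\cB_0)\subset M\cap\cB=\cB_0$.

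Let $\fm$ be the set of $\eta\in\fh$ that agree on $\cB_0$ with some $\xi^\flat$. By the above and Lemma \ref{lem:flat}, $\fm$ is a Lie subalgebra acting on $\cB_0$. The kernel of this action is $\fh_0$, which is therefore an ideal of $\fm$.

Let $H_1$ be a connected closed subgroup of $H$ whose Lie algebra contains $\fm$. Its fixed field lies in $\cB_0$ and is killed by every $\xi^\flat$. By Lemma \ref{lem:kernel} this field is $B$, so $H_1=H$. Now (Ch) gives $[\fm,\fm]=[\fh,\fh]=\fh$, whence $\fm=\fh$. The proper ideal $\fh_0$ is then zero. We have shown that $\cB\subset M$ and that
$$\mu:\fg\to\fh,\qquad\mu(\xi)=\xi^\flat|_\cB,$$
is a surjective morphism of Lie algebras.

Since $G$ is connected, the ideal $\ker\mu$ is stable under $\Ad(G)$. So $G$ acts on $\fg/\ker\mu\simeq\fh$ by a rational representation with differential $\ad\circ\mu$. Apply (G2) to this representation of $G$ and to the adjoint representation of $H$. We obtain invertible matrices $W$ over $\cE$ and $Y$ over $\cB$ such that
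$$\xi W=W\ad(\mu\xi),\qquad\sigma(Y)=Y\Ad(\sigma),\qquad\xi^\flat Y=Y\ad(\mu\xi)$$
for $\xi\in\fg$ and $\sigma\in H$. The matrix $A=(\partial_xY)Y^{-1}$ is fixed by $H$, so its entries lie in $B$. For $Z=YW^{-1}$ we find
$$\wt\xi Z=\bigl(Y\ad(\mu\xi)+\xi(x)AY\bigr)W^{-1}-Y\ad(\mu\xi)W^{-1}=\xi(x)AZ.$$
By Lemma \ref{lem:descent}, applied to each entry, $Z$ has its entries in $N$ and $DZ=AZ$. By Lemma \ref{lem:const}(2), the system $\partial_xY=AY$ has a fundamental matrix over $B$. Hence $Y$ itself has its entries in $B$, and $\Ad$ is trivial. This is absurd.
\end{proof}

\section{The first order case}\label{sec:first}

We now know that $H$ is $\Ga$ or $\Gm$. So $\cB=B(t)$, with $t\notin B$ and
$$\tau(\partial_x)=b\in B,$$
where $\tau=dt$ (the \emph{additive case}) or $\tau=dt/t$ (the \emph{multiplicative case}). By Lemma \ref{lem:step}(3), $t\in M$. For $\xi\in\fg$ we put $\mu(\xi)=\tau(\xi^\flat)$. Then $\partial_x(\mu(\xi))=\xi^\flat b=0$, so $\mu(\xi)\in C$. Moreover
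$$\mu([\xi,\eta])=\xi^\flat(\mu(\eta))-\eta^\flat(\mu(\xi))=0.$$
Thus $\mu$ is a linear form on $\fg$ that vanishes on $[\fg,\fg]$, and
\begin{equation}\label{eq:tau}
\tau(\wt\xi)=\mu(\xi)+\xi(x)\,b\qquad(\xi\in\fg).
\end{equation}

\begin{prop}\label{prop:key}
If $K\cap\cL(x)\ne F$, then there is $\alpha\in F\setminus C$ such that $\partial_y\alpha\in E$ or $\partial_y\alpha/\alpha\in E$.
\end{prop}

\begin{proof}
The Lie algebra of the derived group of $G$ is $[\fg,\fg]$. Apply (G3) to the fixed field of this group. We get $\mu(\xi)=\theta(\xi)$ for all $\xi\in\fg$, where
$$\theta=da+\sum_{i=1}^sc_i\frac{d\chi_i}{\chi_i},$$
the $c_i$ are constants, and $a$ is a $C$-linear combination of the $a_i$. In particular $\partial_ya\in E$, and either $a=0$ or $a\notin E$.

We write $\omega=\tau-\theta$ as a logarithmic form. Consider the numbers $c_1,\dots,c_s$, together with $1$ in the multiplicative case. Choose a basis $\gamma_1,\dots,\gamma_\ell$ of their $\QQ$-span in which they all have integer coordinates. In the multiplicative case, choose it with $\gamma_1=1/n$ for a positive integer $n$. Then $\omega$ takes the shape \eqref{eq:form}, as follows.
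\begin{itemize}
\item In the additive case, $v=t-a$, and each $u_j$ is a nontrivial Laurent monomial in the $\chi_i$.
\item In the multiplicative case, $v=-a$, the element $u_1$ is $t^n$ times a Laurent monomial in the $\chi_i$, and each $u_j$ with $j\ge2$ is a nontrivial Laurent monomial in the $\chi_i$.
\end{itemize}
Since $\wt\xi=\xi$ on $K$, equation \eqref{eq:tau} reads $\omega(\wt\xi)=\xi(x)b$. By Lemma \ref{lem:descent}, $v,u_j\in N$ and $\omega(D)=b$. By Lemma \ref{lem:sep},
$$v\in B+E\quad\text{and}\quad u_j\in B^\times E^\times\quad(1\le j\le\ell).$$

Suppose that some $u_j$ is a nontrivial monomial in the $\chi_i$. Write $u_j=\alpha e$ with $\alpha\in B^\times$ and $e\in E^\times$. Then $\alpha\in K\cap B=F$. Also $\alpha\notin C$, because $u_j\notin E$, and $\partial_y\alpha/\alpha\in E$. So $\alpha$ is as required.

Suppose that we are in the multiplicative case and $a\ne0$. Write $a=\alpha+e$ with $\alpha\in B$ and $e\in E$. In the same way, $\alpha\in F\setminus C$ and $\partial_y\alpha\in E$.

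Two possibilities remain. In the additive case with $\ell=0$, we have $Dv=b$ and $v\in B+E$, so $b$ has a primitive in $B$. In the multiplicative case with $a=0$ and $\ell=1$, we have $Du_1/u_1=nb$ and $u_1\in B^\times E^\times$, so $nb$ is the logarithmic derivative of an element of $B$. Either conclusion forces $t\in B$, which is false.
\end{proof}

\begin{prop}\label{prop:link}
Assume that $\ol{E(x)}\cap\cL(x)\ne F$. Then there are $\alpha\in F\setminus C$, $e\in E\setminus C$ and $c\in C^\times$ satisfying one of the relations
\begin{equation}\label{eq:link}
e'=c\,\frac{\alpha'}{\alpha},\qquad\frac{e'}{e}=c\,\alpha',\qquad\frac{e'}{e}=c\,\frac{\alpha'}{\alpha}.
\end{equation}
In particular, $x$ is linked to $e$.
\end{prop}

\begin{proof}
Take $\alpha$ as in Proposition \ref{prop:key}. Then $E(\alpha)$ is a Picard--Vessiot extension of $E$ with group $\Ga$ or $\Gm$, and its algebraic closure is $\ol{E(x)}$. We may therefore start again with $\cE=E(\alpha)$ and $K=\ol{E(x)}$, choosing $B$, $t$ and $b$ anew. Now $M=N$.

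Let $\theta=d\alpha$ or $\theta=d\alpha/\alpha$, according to the group, and let $\xi$ be the generator of $\fg$ with $\theta(\xi)=1$. As $\alpha\in F$, this means that $\xi(x)\,\theta(\partial_x)=1$. We have $\wt\xi=\xi(x)D$, since the two sides agree on $E$ and on $B$. With $c=-\mu(\xi)$, equation \eqref{eq:tau} becomes
$$\tau(D)=b-c\,\theta(\partial_x)\in B.$$
By Lemma \ref{lem:const}(3), $t=t_0+e$ in the additive case and $t=t_0e$ in the multiplicative case, with $t_0\in B$ and $e\in E$. Since $t\notin B$, the element $e$ is not constant.

Let $\epsilon=de$ or $\epsilon=de/e$ accordingly. Then
$$\epsilon(\partial_x)=\tau(\partial_x)-\tau(D)=c\,\theta(\partial_x).$$
In particular $c\ne0$. The relation $e'=c\alpha'$ is impossible, because $E\cap F=C$. This leaves the three relations \eqref{eq:link}.

Finally, choose $w\in U$ with $w'=\alpha'$ if $\theta=d\alpha$, and with $w'=\alpha'/\alpha$ otherwise. Then $x,\alpha,w,cw,e$ are successively linked.
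\end{proof}

\section{The inversion theorem}\label{sec:inversion}

\begin{thm}\label{thm:main}
Let $x,y\in U\setminus C$. We have $y\in\cL(x)$ and $x\in\cL(y)$ if and only if $x$ and $y$ are linked.
\end{thm}

\begin{proof}
Linked elements satisfy $\cL(x)=\cL(y)$. For the converse, fix a tower $E_0\subset\dots\subset E_m$ over $y$. We prove by induction on $m$ that every nonconstant $x\in E_m$ with $y\in\cL(x)$ is linked to $y$.

If $m=0$, then $x$ and $y$ are algebraically dependent. Let $m\ge1$ and $E=E_{m-1}$. By induction we may assume that $x\notin E$. Then $y\notin\ol{C(x)}$, whereas $y\in\ol{E(x)}\cap\cL(x)$. Proposition \ref{prop:link}, applied with $K=E_m$, shows that $x$ is linked to some $e\in E\setminus C$. We have $y\in\cL(x)=\cL(e)$. By induction $e$ is linked to $y$, and hence so is $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
A composition of algebraic functions, exponentials and logarithms is elementary, and so is its inverse.

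Conversely, assume that $f$ and its inverse are $\cL$-functions. Let $k$ be the differential field generated over $\CC$ by $x=z$ and $y=f$. Choose $U\supset k$ as in Section \ref{sec:not}, with $C=\CC$.

A chain of algebraic and Picard--Vessiot extensions of $\CC(x)$ whose last field contains $k$ yields, by composition with $k$, a similar chain over $k$. By the uniqueness of Picard--Vessiot extensions, the latter embeds in $U$ over $k$. Hence $y\in\cL(x)$. Composition with $f$ identifies the differential field generated by the variable and the inverse of $f$ with $(k,\partial_y)$. So the same argument gives $x\in\cL(y)$.

By Theorem \ref{thm:main}, $x$ and $y$ are linked through elements $u_0,\dots,u_n$. The field $k(u_1,\dots,u_{n-1})$ arises from $k$ by adjoining algebraic elements and solutions of first order linear equations, with no new constants. It therefore embeds over $k$ in the field of meromorphic functions on a smaller disc. On a suitable such disc, each $u_{i+1}$ is an algebraic function of $u_i$, a constant multiple of $e^{u_i}$, or $\log u_i$ plus a constant.
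\end{proof}

\section{Applications}\label{sec:app}

In this section $C=\CC$, $y=z$ and $E=\ol{\CC(z)}$. As in the last proof, the finitely many elements of $U$ that we construct are regarded as functions on a small disc.

\subsection{Inverses of special functions}\label{sec:special}

\begin{proof}[Proof of Corollary \ref{cor:A}]
The condition is sufficient by Theorem \ref{thm:A}. Conversely, the hypothesis says that $x=f$ lies in $K\setminus E$, where $K$ is the algebraic closure of a Picard--Vessiot extension of $E$. If the inverse of $f$ is an $\cL$-function, then $z\in\cL(x)$, while $z\notin\ol{\CC(x)}$. So Proposition \ref{prop:link} applies. In \eqref{eq:link}, $e$ is an algebraic function of $z$, and $f$ is an algebraic function of $\alpha$. Up to constants, the three relations say that $\alpha$ is $\exp(e/c)$, $c^{-1}\log e$ or $e^{1/c}$, the last expression denoting a power of the function $e$.
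\end{proof}

\begin{example}
If $f=\beta_1\circ\varphi\circ\beta_2$ as in Corollary \ref{cor:A}, then $f$ and $f'$ are algebraically dependent over $\CC(z)$. They are independent for $\operatorname{erf}$ and $\operatorname{Ei}$, which are nonelementary integrals of transcendental elementary functions. They are also independent for $\operatorname{Ai}$ and $J_0$, whose equations have Galois group $\operatorname{SL}_2(\CC)$. So none of these four functions has an inverse that is an $\cL$-function.
\end{example}

\begin{example}
Let $f=ze^z$ and $\lambda=1$, or let $f=z-\varepsilon\sin z$ and $\lambda=i$, with $\varepsilon\neq0$. Suppose that $f=\beta_1\circ\varphi\circ\beta_2$. Then $\varphi\circ\beta_2$ is transcendental, and algebraically dependent on $e^{\lambda z}$ over $E$. By the Kolchin--Ostrowski theorem \cite{Kolchin}, $\varphi\ne\log$, and $(\varphi\circ\beta_2)^me^{n\lambda z}\in E$ for some nonzero integers $m,n$.

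Logarithmic differentials of algebraic functions have only simple poles, while a nonzero exact differential has a multiple pole. This excludes the case where $\varphi$ is a power. For $\varphi=\exp$, it shows that $m\beta_2+n\lambda z$ is constant. Then $f$ is algebraic over $\CC(e^{\lambda z})$, which is false. Thus neither Lambert's function nor the solution of Kepler's equation is an $\cL$-function.
\end{example}

\subsection{Composition of holonomic functions}\label{sec:comp}

We shall use the following two results of Roques and Singer \cite[Sections 3 and 7.2]{RS}, stated here over $E$. Let $\alpha\in U\setminus E$, and let $g$ be holonomic and algebraic over $E(\alpha)$.
\begin{enumerate}
\item[(RS1)] If $\alpha'\in E$, then $g\in E[\alpha]$.
\item[(RS2)] If $\alpha'/\alpha\in E$, then $g\in E[\vartheta,\vartheta^{-1}]$ for some $\vartheta$ of which $\alpha$ is an integer power.
\end{enumerate}

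\begin{lem}\label{lem:examples}
Let $q$ be an exponential polynomial.
\begin{enumerate}
\item If $u'$ is algebraic, then $q\circ u$ is holonomic.
\item If $p$ is an exponential polynomial of rank one, then $q\circ p^{-1}$ is holonomic.
\end{enumerate}
\end{lem}

\begin{proof}
The $E$-span of the functions $q^{(j)}\circ u$ is finite dimensional and stable under $d/dz$. A function satisfying a linear differential equation over $E$ satisfies one over $\CC(z)$, and (1) follows. For (2), note that $p^{-1}$ is an algebraic function or a constant multiple of the logarithm of one. So its derivative is algebraic, and (1) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The condition is sufficient by Lemma \ref{lem:examples}, since it gives $f\circ g=q\circ u$.

Conversely, suppose that $h=f\circ g$ is holonomic. Put $x=g$ and $F=\ol{\CC(x)}$. Let $\cE$ be a Picard--Vessiot extension of $E$ containing $g$ and $h$, and let $K=\ol\cE$. We have $x\notin E$, because $g$ is transcendental. Since $f$ is holonomic and transcendental, $h$ satisfies a linear equation in $\partial_x$ over $F$, and $h\notin F$. So $K\cap\cL(x)\ne F$. By Proposition \ref{prop:key}, there is $\alpha\in F\setminus\CC$ with $\alpha'\in E$ or $\alpha'/\alpha\in E$.

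We first determine $g$. Recall that $E$ and $F$ are linearly disjoint over $\CC$.
\begin{itemize}
\item If $\alpha'\in E$, then (RS1) gives $g\in F\cap E[\alpha]=\CC[\alpha]$. We set $u=\alpha$.
\item If $\alpha'/\alpha\in E$, then (RS2) gives $\vartheta\in F$ with $\vartheta'/\vartheta\in E$ and $g\in F\cap E[\vartheta,\vartheta^{-1}]=\CC[\vartheta,\vartheta^{-1}]$. We set $u=\log\vartheta$.
\end{itemize}
In both cases $u'\in E$ and $g=p\circ u$ with $p$ of rank one.

We now determine $h$. Since $\alpha\notin E$, there is $\xi\in\fg$ with $\xi\alpha=1$ in the first case, and with $\xi\vartheta=\vartheta$ in the second. Then $\xi=\partial_u$ on $F$, so $\xi(x)\partial_x=\partial_u$ and
$$\partial_u=\xi-\xi^\flat\quad\text{on }K.$$
As $u'\in E$, the derivation $\xi$ commutes with $\partial_u$, and hence with $\xi^\flat$.

The derivation $\xi$ preserves the finite dimensional space of solutions in $K$ of the equation of $h$ over $E$. By Lemma \ref{lem:flat}, $\xi^\flat$ preserves the space of solutions in $K$ of the equation of $h$ over $F$. So $h$ is killed by a nonzero polynomial in $\xi$ and by a nonzero polynomial in $\xi^\flat$, both with constant coefficients. Consequently the elements $\xi^i(\xi^\flat)^jh$ span a finite dimensional $\CC$-space, and this space is stable under $\partial_u$.

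Therefore $h$ satisfies a linear equation in $\partial_u$ with constant coefficients. That is, $h=q\circ u$ for an exponential polynomial $q$. It follows that $f=q\circ p^{-1}$.
\end{proof}

\subsection{Holonomic functions with holonomic inverse}\label{sec:holinv}

\begin{proof}[Proof of Corollary \ref{cor:B}]
The condition is sufficient by Lemma \ref{lem:examples}(2).

Conversely, apply Theorem \ref{thm:B} to $f$ and its inverse $g$. We get $f=q\circ p^{-1}$ with $p$ of rank one, and $z=q\circ u$ with $u'$ algebraic. Then $q'\circ u=1/u'$ is algebraic over $\CC(q\circ u)$. So $q$ and its derivatives generate a field of transcendence degree one over $\CC$.

Write $q(T)=\sum_jq_j(T)e^{\lambda_jT}$ with distinct $\lambda_j$ and nonzero $q_j$. The span of $q$ and its derivatives contains every $e^{\lambda_jT}$, and it contains $Te^{\lambda_jT}$ whenever $q_j$ is not constant. Now $T$ and the exponentials of $\QQ$-linearly independent multiples of $T$ are algebraically independent. Hence either $q$ is a polynomial, or all the $q_j$ are constant and the $\lambda_j$ span a line over $\QQ$. In both cases $q$ has rank one.
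\end{proof}

\begin{thebibliography}{BCDJ08}

\bibitem[Ax71]{Ax} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[BCFN21]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag and J.~Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[Bor91]{Borel} A.~Borel, \emph{Linear algebraic groups}, 2nd ed., Graduate Texts in Mathematics 126, Springer, 1991.

\bibitem[BCDJ08]{BCDJ} M.~Bronstein, R.~M. Corless, J.~H. Davenport and D.~J. Jeffrey, \emph{Algebraic properties of the Lambert $W$ function from a result of Rosenlicht and of Liouville}, Integral Transforms Spec. Funct. \textbf{19} (2008), 709--712.

\bibitem[HS85]{HS} W.~A. Harris, Jr. and Y.~Sibuya, \emph{The reciprocals of solutions of linear ordinary differential equations}, Adv. Math. \textbf{58} (1985), 119--132.

\bibitem[JPS20]{JPS} A.~Jim\'enez-Pastor, V.~Pillwein and M.~F. Singer, \emph{Some structural results on $D^n$-finite functions}, Adv. in Appl. Math. \textbf{117} (2020), 102027.

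\bibitem[Kho14]{Kh} A.~Khovanskii, \emph{Topological Galois theory}, Springer Monographs in Mathematics, Springer, 2014.

\bibitem[Kol68]{Kolchin} E.~R. Kolchin, \emph{Algebraic groups and algebraic dependence}, Amer. J. Math. \textbf{90} (1968), 1151--1164.

\bibitem[PS03]{vdPS} M.~van der Put and M.~F. Singer, \emph{Galois theory of linear differential equations}, Grundlehren der mathematischen Wissenschaften 328, Springer, 2003.

\bibitem[Ris79]{Risch} R.~H. Risch, \emph{Algebraic properties of the elementary functions of analysis}, Amer. J. Math. \textbf{101} (1979), 743--759.

\bibitem[Rit25]{Ritt} J.~F. Ritt, \emph{Elementary functions and their inverses}, Trans. Amer. Math. Soc. \textbf{27} (1925), 68--90.

\bibitem[RS22]{RS} J.~Roques and M.~F. Singer, \emph{On the algebraic dependence of holonomic functions}, Ann. H. Lebesgue \textbf{5} (2022), 141--177.

\bibitem[Ros69]{Ros69} M.~Rosenlicht, \emph{On the explicit solvability of certain transcendental equations}, Publ. Math. IH\'ES \textbf{36} (1969), 15--22.

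\bibitem[Ros76]{Ros76} M.~Rosenlicht, \emph{On Liouville's theory of elementary functions}, Pacific J. Math. \textbf{65} (1976), 485--492.

\bibitem[Sin86]{Singer} M.~F. Singer, \emph{Algebraic relations among solutions of linear differential equations}, Trans. Amer. Math. Soc. \textbf{295} (1986), 753--763.

\bibitem[Sta80]{Stanley} R.~P. Stanley, \emph{Differentiably finite power series}, European J. Combin. \textbf{1} (1980), 175--188.

\bibitem[Ste80]{Steinmetz} N.~Steinmetz, \emph{\"Uber die faktorisierbaren L\"osungen gew\"ohnlicher Differentialgleichungen}, Math. Z. \textbf{170} (1980), 169--180.

\end{thebibliography}

\end{document}
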